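# Gaussian free field fluctuations of the six-vertex model at non-zero slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the six-vertex model with arbitrary weights satisfying $\Delta<1$. In every state obtained from cylinders with a non-zero, non-extremal tilt, we prove that the height function converges to a Gaussian free field with explicit covariance. For every non-zero slope in the open square $(-1,1)^2$, we construct a Gibbs measure with sharp logarithmic variance and Gaussian free field fluctuations along monotone paths. We also prove Haldane's Luttinger-liquid description of long-wavelength magnetization fluctuations in the XXZ chain, for all $\Delta<1$ and all non-zero, unsaturated magnetizations. The proofs use no perturbation theory, correlation inequality, completeness of the Bethe ansatz or form-factor series.

## 1. Introduction

### 1.1 Background

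A height function is a map $h:\mathbb Z^2\to\mathbb Z$, defined up to a constant, that changes by $\pm1$ along each edge. A unit square has weight $a$ if $h$ is affine on it with gradient $\pm(1,1)$, weight $b$ if the gradient is $\pm(1,-1)$, and weight $c$ otherwise. We assume throughout that
$$\Delta=\frac{a^2+b^2-c^2}{2ab}<1 .$$
The height is predicted to fluctuate like a Gaussian free field (GFF) at every slope in $(-1,1)^2$, except at slope zero when $\Delta<-1$ [NK]. The corresponding prediction for the XXZ chain is Haldane's Luttinger-liquid conjecture [H].

The best previous results are the following.

* **Free fermions.** For $\Delta=0$, dimer theory covers all slopes [KOS]. Small perturbations of free fermions are treated in [BM, GMT].
* **Zero slope.** For $a=b=1$, logarithmic variance was proved for $1\le c\le2$ in [DKMO]. Duminil-Copin, Kozlowski, Lammers and Manolescu proved GFF convergence for $-1\le\Delta\le-\frac12$ [DKLM]. The preprint [OAI] extends this to $a=b=1$, $0<c\le2$, and [ADHLM] treats domains.
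* **Non-zero slope.** Condensation of Bethe roots and free energies are known [K, DKKMT, BO]. Correlation asymptotics for the XXZ chain were derived in [KKMST] by a series resummation that is not fully rigorous.

To my knowledge, for $\Delta<1$ and away from the perturbative regime, neither a central limit theorem nor sharp variance asymptotics was known at any non-zero slope.

### 1.2 Results

Write $(a:b:c)=(\mathfrak s(\zeta-\theta):\mathfrak s(\theta):\mathfrak s(\zeta))$ with $0<\theta<\zeta$, where

* $\mathfrak s=\sin$, $\Delta=-\cos\zeta$ and $0<\zeta<\pi$, if $|\Delta|<1$;
* $\mathfrak s(x)=x$ and $\zeta=1$, if $\Delta=-1$;
* $\mathfrak s=\sinh$ and $\Delta=-\cosh\zeta$, if $\Delta<-1$.

Put $[x]=i\,\mathfrak s(-ix)$, $\eta=i\zeta$, and
$$p(\lambda)=\frac{\mathfrak s(\zeta)}{2\pi[\lambda+\eta/2][\lambda-\eta/2]},\qquad K(\lambda)=\frac{\mathfrak s(2\zeta)}{2\pi[\lambda+\eta][\lambda-\eta]} .$$
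The *dressing* $g^{\rm dr}$ of a function $g$ is the solution of
$$g^{\rm dr}(\lambda)+\int_{-Q}^QK(\lambda-\mu)\,g^{\rm dr}(\mu)\,d\mu=g(\lambda).$$
Given $m\in(0,1)$, choose $Q$ so that $\rho=p^{\rm dr}$ has mass $(1-m)/2$ on $[-Q,Q]$. For $0\le\theta<\zeta/2$, let $\rho_\theta=p(\cdot-i\theta)^{\rm dr}$ and
$$Z=1^{\rm dr}(Q),\qquad z_\theta=\frac{\rho_\theta(Q)}{\rho(Q)},\qquad m_\theta=1-2\int_{-Q}^Q\rho_\theta,\qquad \mathsf v=-\frac{(p')^{\rm dr}(Q)}{\rho(Q)} .$$
Extend to $\theta\in[0,\zeta]$ by $z_{\zeta-\theta}=-\bar z_\theta$ and $m_{\zeta-\theta}=-m_\theta$. We shall see that both functions extend continuously to $\theta=\zeta/2$, that $Z,\mathsf v>0$, and that $\operatorname{Im}z_\theta>0$ for $0<\theta<\zeta$.

For a signed measure $\varphi$ on $\mathbb R^2$ of total mass zero, set
$$h_n(\varphi)=\int(h-\mathbb Eh)(\lfloor nx\rfloor)\,\varphi(dx).$$
We say that $h_n(\varphi)$ *has a GFF limit with embedding* $\mathbf z:\mathbb R^2\to\mathbb C$ if it converges, in law and in variance, to a centred Gaussian of variance
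$$-\frac{2Z^2}{\pi^2}\iint\log|\mathbf z(x)-\mathbf z(y)|\,\varphi(dx)\varphi(dy).\tag{1.1}$$

**Theorem 1.** Let $\Delta<1$ and $0<m<1$. Consider the model on the cylinder $(\mathbb Z/L\mathbb Z)\times\mathbb Z$ with $N$ descents in each row, where $L,N$ are even and $N/L\to(1-m)/2$. Every local limit point of these measures has slope $(m,m_\theta)$ and satisfies
$$\operatorname{Var}\big(h(x)-h(0)\big)=\frac{4Z^2}{\pi^2}\log|x|+O\big(\sqrt{\log|x|}\big)\qquad(|x|\to\infty).\tag{1.2}$$
For every $\varphi\in C_c^\infty(\mathbb R^2)$ of mean zero, $h_n(\varphi)$ has a GFF limit with embedding $\mathbf z(x)=x_1+z_\theta x_2$.

When $a=b$ we have $m_\theta=0$. By symmetry, Theorem 1 then covers all non-zero slopes on the coordinate axes, for every $c>0$. This includes square ice and the antiferroelectric regime $c>2$, where the model is localized at slope zero.

**Theorem 2.** Let $\Delta<1$ and $\mathbf s\in(-1,1)^2\setminus\{0\}$. There exist a translation-invariant Gibbs measure of slope $\mathbf s$, a value $m\in(0,1)$, a cone $\mathcal C=\{\pm x_1x_2\ge0\}$, and a real-linear map $\mathbf z$ with no zero on $\mathcal C\setminus\{0\}$, such that:

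1. Formula (1.2) holds for $x\in\mathcal C$, in particular along both axes.
2. Let $\gamma$ be a path of finitely many axis-parallel segments, any two of whose points differ by a vector in $\mathcal C$. If $\varphi$ is carried by $\gamma$ and has a smooth density of mean zero on each segment, then $h_n(\varphi)$ has a GFF limit with embedding $\mathbf z$.

**Corollary 3.** Let $\Delta<1$, and let $H$ be the XXZ Hamiltonian
$$-\frac1{2\mathfrak s(\zeta)}\sum_x\big(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}+\Delta\sigma^3_x\sigma^3_{x+1}\big)$$
in the sector of magnetization $m\in(0,1)$, minus its ground-state energy. For real $f\in C_c^\infty(\mathbb R)$, put $\sigma(f)=\sum_xf(x/n)(\sigma_x^3-m)$. Let $L\to\infty$ along any sequence as in Theorem 1 for which the ground states converge, and then let $n\to\infty$. Then $\sigma(f)$ is asymptotically Gaussian in the ground state, and
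$$\big\langle\sigma(f)\,e^{-intH}\sigma(g)\big\rangle\longrightarrow\frac{Z^2}{\pi^2}\int|k|\,e^{-it\mathsf v|k|}\,\overline{\hat f(k)}\,\hat g(k)\,dk,\qquad \hat f(k)=\int f(x)e^{ikx}dx.$$

Thus there is a single sound mode, and the Luttinger parameter is $Z^2$, as predicted in [H, KBI].

**What is not proved.** For slopes outside the family in Theorem 1, I obtain the GFF only along monotone paths, not on the whole plane. I do not prove uniqueness of the Gibbs measure of a given slope. The oscillating and transverse correlations of the XXZ chain are not treated.

### 1.3 Method

As in [DKLM], we study the spectral measure of the height under commuting transfer matrices. We identify it by a different mechanism.

Derivatives of the ground state with respect to a twist or an inhomogeneity behave like height fields. Slavnov's formula gives their Gram matrix as $\log L$ times a form of rank two, plus $O(1)$ (§3). For one combination, the squared norm matches a commutator sum rule up to $O(1)$. This forces the spectral measure onto a single sound mode, apart from a finite total mass (§4), and determines the covariance (§5). Gaussianity comes from a two-row Yang–Baxter identity and a Gronwall argument (§6). General slopes are reached by crossing rows (§7).

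Several ideas are borrowed. The expansion in Lemma 3.1 is that of [KMT]. Relation (3.5) is akin to the symmetry of generalized currents in [P]. Section 6 uses Sutherland's equation [Su] and Stein's method. Section 7 uses Baxter's $Z$-invariance [B], and creates crossings at parallel arrows as in [BB].

Below, $C$ and $\epsilon$ are positive constants independent of $L$ and $n$.

## 2. Preliminaries

### 2.1 Transfer matrices

A row is the sequence $\sigma_t(x)=h(x,t)-h(x-1,t)$. Put $\mathsf n_x=(1-\sigma(x))/2$. Let $R(w)$ be the $4\times4$ matrix with entry $[w+\eta]$ for $\pm\pm\to\pm\pm$, entry $[w]$ for $\pm\mp\to\pm\mp$, and entry $[\eta]$ for $\pm\mp\to\mp\pm$. With inhomogeneities $v_x=\eta/2+\xi_x$ and twist $s$, define
$$\begin{pmatrix}A(u)&B(u)\\ C(u)&D(u)\end{pmatrix}=R_{0L}(u-v_L)\cdots R_{01}(u-v_1),\qquad T=A+e^{2\pi is}D .$$
Unless stated otherwise, the model is *homogeneous*: $\xi=0$ and $s=0$. We use these standard facts [KBI].

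* The operators $T(u)$ commute. For real $\xi$ and $s$ we have $A(u)^*=D(\bar u)$, so they are normal.
* Let $u_\theta=\eta/2-i\theta$. Up to a constant and conjugation by a fixed diagonal sign matrix, $T(u_\theta)$ is the transfer matrix with parameter $\theta$. Its parts $A$ and $D$ correspond to $h(0,1)-h(0,0)=+1$ and $-1$. Reflecting the ring turns $T(u)$ into $T(-u)$.
* $T(\pm\eta/2)\propto U^{\pm1}$, where $U$ is the shift, $UO_xU^{-1}=O_{x+1}$. Also $D(\eta/2)=\mathsf n_1T(\eta/2)$.
* If $P$ is the swap, then $\check R(w)=PR(w)/[w+\eta]=\exp(-iw\,\mathsf e+O(w^3))$ is unitary for real $w$. It intertwines the exchange of two adjacent inhomogeneities. The operator $\mathsf e_x$ on sites $x,x+1$ is the XXZ energy density, normalized to vanish on parallel spins.

We suppress the sign conjugation. Let $\psi$ be the unit Perron–Frobenius vector and $\Lambda(u)$ its eigenvalue. Put
$$\mathsf P(u)=T(u)/\Lambda(u),\qquad\ell(u)=1-\mathsf P(u),\qquad\mathsf P_\theta=\mathsf P(u_\theta).$$
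For an operator $O$, write $\bar O=O-\langle\psi,O\psi\rangle$. Then $H=\sum_x\bar{\mathsf e}_x\ge0$ and $\mathsf P(\eta/2+\xi)=U(1-i\xi H+O(\xi^2))$.

### 2.2 Bethe roots

Let
$$\mathsf f(x,y)=\frac{[x-y+\eta]}{[x-y]},\qquad\mathsf g(x,y)=\frac{[\eta]}{[x-y]},\qquad\mathsf t(x,y)=\frac{[\eta]}{[x-y][x-y+\eta]} .$$
A set used as an argument means the product over that set. Note that $\mathsf t(\lambda,\eta/2+\xi)=2\pi i\,p(\lambda-\xi)$ and $\mathsf t(x,y)+\mathsf t(y,x)=2\pi iK(x-y)$. Put $\mathsf a(u)=\prod_x[u-v_x+\eta]$ and $\mathsf d(u)=\prod_x[u-v_x]$. For $\nu=(\nu_1,\dots,\nu_N)$, define
$$\Psi(\nu)=\prod_k\frac{B(\nu_k)}{\mathsf a(\nu_k)}\,|{+}\cdots{+}\rangle,\qquad \mathfrak a_\nu(u)=e^{2\pi is}\,\frac{\mathsf d(u)\,\mathsf f(u,\nu)}{\mathsf a(u)\,\mathsf f(\nu,u)} .$$

We use the following results of Yang–Yang and Kozlowski [YY, K].

> The number $Q$ exists, is unique, depends continuously on $m$, and tends to $0$ as $m\to1$. If $\Delta<-1$, then $Q<\pi/2$. We have $\rho>0$ and $\sup_\lambda\int_{-Q}^Q|K(\lambda-\mu)|\,d\mu<1$. For large $L$, $\psi\propto\Psi(\lambda)\ne0$, where $\lambda_1<\dots<\lambda_N$ are real, symmetric about $0$, and solve
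> $$\mathcal Z(\lambda_j)=j-\tfrac{N+1}2,\qquad\mathcal Z(u)=s+\sum_x\int_0^{u-\xi_x}p-\sum_j\int_0^{u-\lambda_j}K .$$
> Moreover $\lambda_N\to Q$ and $L^{-1}\sum_j\delta_{\lambda_j}\to\rho\,1_{[-Q,Q]}$.

Write $\mathfrak a=\mathfrak a_\lambda=e^{2\pi i\mathcal Z}$. Then $\Lambda(u)=\mathsf a(u)\mathsf f(\lambda,u)(1+\mathfrak a(u))$.

Near $[-Q,Q]$ we have $\mathcal Z'/L\to\rho$ with all derivatives. Hence, for smooth $g$,
$$\sum_j\frac{g(\lambda_j)}{\mathcal Z'(\lambda_j)}=\int_{\lambda_1}^{\lambda_N}g+O(1/L).\tag{2.1}$$
Let $\mathsf B_{jk}=K(\lambda_j-\lambda_k)/\mathcal Z'(\lambda_k)$. By the Neumann series, the entries of $(1+\mathsf B)^{-1}-1$ are $O(1/L)$. By (2.1), $(1+\mathsf B)^{-1}$ acts on smooth functions as the dressing with $\lambda_N$ in place of $Q$, up to $O(1/L)$.

In particular, the roots depend analytically on $(\xi,s)$ near $0$. We label a deformation by an index $\alpha$, which is $\star$ for the twist and the value $\xi$ for an inhomogeneity. The root velocities are $\dot\lambda^\alpha_k=-F_\alpha(k)/\mathcal Z'(\lambda_k)$, where
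$$F_\star=(1+\mathsf B)^{-1}\mathbf 1,\qquad F_\xi=-(1+\mathsf B)^{-1}\big(p(\lambda_j-\xi)\big)_j .$$
We use this formula for all complex $\xi$ with $|\operatorname{Im}\xi|<\zeta/2$.

### 2.3 Three elementary lemmas

**Lemma 2.1.** We have $Z>0$, $\mathsf v>0$, and $\operatorname{Im}z_\theta\ge\epsilon\theta$ for $0\le\theta<\zeta/2$. Also
$$\int_{-Q}^Qg'\,1^{\rm dr}=Z\,\big(g^{\rm dr}(Q)-g^{\rm dr}(-Q)\big).\tag{2.2}$$
Consequently $\partial_\theta m_\theta=-4Z\rho(Q)\operatorname{Im}z_\theta\le0$.

*Proof.* For (2.2), differentiate the equations for $g^{\rm dr}$ and $1^{\rm dr}$, multiply by $1^{\rm dr}$ and $g^{\rm dr}$ respectively, add and integrate. The double integrals cancel because $K'$ is odd. The formula for $\partial_\theta m_\theta$ follows because dressing is symmetric.

The kernel $K$ has constant sign. If $K_Q$ is the integral operator on $[-Q,Q]$, then $1^{\rm dr}=\sum_jK_Q^{2j}(1-K_Q1)>0$.

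Let $\mathcal G$ be the cone of mixtures of centred Gaussian densities, periodized modulo $\pi$ when $\Delta<-1$. It is closed under convolution. It contains the functions with Fourier transforms $\cosh\alpha t/\cosh\beta t$, $\sinh\alpha t/\sinh\beta t$ and $e^{-\beta|t|}$ for $0\le\alpha<\beta$, since these are Laplace transforms in $t^2/2$ of Brownian hitting times. Convolution with an element of $\mathcal G$ preserves odd functions that are non-negative on the right half of the line or circle.

Let $F=\operatorname{Im}\rho_\theta$, an odd function. If $\Delta\ge0$, then $-K\in\mathcal G$, because $\hat K(t)=\sinh((\frac\pi2-\zeta)t)/\sinh(\frac\pi2t)$. Also $\operatorname{Im}p(\lambda-i\theta)$ is a positive multiple of $\sinh2\lambda\sin2\theta$. The Neumann series gives $F(Q)\ge\operatorname{Im}p(Q-i\theta)\ge\epsilon\theta$.

If $\Delta<0$, invert $1+K$ on the whole line or circle. This gives
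$$F=-\int_0^\theta g_r'\,dr+\mathcal R*(F1_{|\lambda|>Q}),\qquad\hat g_r(t)=\frac{\cosh rt}{2\cosh(\zeta t/2)},\qquad\hat{\mathcal R}=\frac{\hat K}{1+\hat K}.$$
Here $\hat{\mathcal R}/\hat g_0$ equals $\sinh((\frac\pi2-\zeta)t)/\sinh(\frac{\pi-\zeta}2t)$ or $e^{-\zeta|t|/2}$. So $\mathcal R\in\mathcal G$, with mass at most $\frac12$. Iteration gives $F(Q)\ge-\int_0^\theta g_r'(Q)\,dr\ge\epsilon\theta$. Finally, $\mathsf v=\partial_\theta\operatorname{Im}z_\theta|_{\theta=0}$. ∎

Let $\mathcal O$ be a thin open symmetric rectangle around the segment $[-\eta/2,\eta/2]$, and let $\mathcal O^+$ be its upper half. We may shrink $\mathcal O$ finitely many times.

**Lemma 2.2.** On $\mathcal O^+$ we have $|\mathfrak a(u)|=|\mathfrak a(\bar u)|^{-1}\le e^{-\epsilon L\operatorname{Im}u}$. The function $\Lambda$ has no zero in $\mathcal O$.

*Proof.* Near $0$, use $\mathcal Z'/L\to\rho>0$. For $0<y\le\zeta/2$, put $r=\mathfrak s(\zeta/2+y)/\mathfrak s(\zeta/2-y)>1$. Then $|\mathsf d/\mathsf a|(iy)=r^{-L}$, and
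$$\Big|\frac{\mathsf f(iy,\lambda_j)}{\mathsf f(\lambda_j,iy)}\Big|^2=\frac{[\lambda_j]^2+\mathfrak s(\zeta+y)^2}{[\lambda_j]^2+\mathfrak s(\zeta-y)^2}\le\min(r^2,C).$$
Since $N<L/2$, the bound follows on the segment, and near it by continuity. On $\mathcal O\cap\mathbb R$, the zeros of $1+\mathfrak a$ are simple and cancel the poles of $\mathsf f(\lambda,u)$. ∎

**Lemma 2.3.** Suppose holomorphic functions $G_L$ on a fixed domain in $\mathbb C^k$, with values in Hilbert spaces, satisfy $\|G_L\|\le C\operatorname{dist}(\cdot,Y)^{-C}$, where $Y$ is a fixed finite union of real hyperplanes. Then they are locally uniformly bounded.

*Proof.* The function $\log\|G_L\|$ is subharmonic, and $\log\operatorname{dist}(\cdot,Y)$ is locally integrable. ∎

## 3. Two consequences of Slavnov's formula

Let $\nu_{\hat k}$ denote $\nu$ with $\nu_k$ removed, and $\nu^{k\to u}$ denote $\nu$ with $\nu_k$ replaced by $u$. For a symmetric function $G$, put
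$$G^{k,u}(\nu)=\frac{\mathsf f(\nu_{\hat k},\nu_k)}{\mathsf f(\nu,u)}\,G(\nu^{k\to u}).$$
At $s=0$, the standard action formulas [KBI] are
$$\frac{A(u)\Psi}{\mathsf a(u)\mathsf f(\nu,u)}=\Psi+\sum_k\mathsf g(u,\nu_k)\Psi^{k,u},\qquad\frac{D(u)\Psi}{\mathsf a(u)\mathsf f(\nu,u)}=\mathfrak a_\nu(u)\Psi+\sum_k\mathsf g(u,\nu_k)\mathfrak a_\nu(\nu_k)\Psi^{k,u}.\tag{3.1}$$
Slavnov's formula [Sl, KMST], valid with twist and inhomogeneities, states that
$$\mathcal S(\nu):=\langle\psi,\Psi(\nu)\rangle=\text{const}\cdot\frac{\prod_{j,k}[\lambda_j-\nu_k+\eta]}{\prod_{k<l}[\nu_k-\nu_l]}\det M(\nu).$$
Here $M(\nu)_{jk}=M_j(\nu_k)$ and $M_j(u)=\mathsf t(\lambda_j,u)-\mathfrak a(u)\mathsf t(u,\lambda_j)$. In particular
$$M:=M(\lambda)=2\pi i\,(1+\mathsf B)\operatorname{diag}(\mathcal Z'(\lambda_k)).$$
With $E_\nu(u)=\prod_l[\nu_l-u+\eta]/[\lambda_l-u+\eta]$, the Vandermonde factors cancel to give
$$\frac{\mathcal S^{k,u}(\nu)}{\mathcal S(\nu)}=\frac{E_\nu(\nu_k)}{E_\nu(u)\,\mathsf g(\nu_k,u)}\cdot\frac{\det M(\nu^{k\to u})}{\det M(\nu)} .\tag{3.2}$$

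Let $\phi$ and $\Phi_0$ be the components of $\partial_s\psi$ and $\partial_{\xi_1}\psi$ orthogonal to $\psi$. Differentiating the eigenvalue equation gives $\ell(u)\,\partial\psi=(\partial T(u))\psi/\Lambda(u)$ modulo $\psi$. In particular
$$(1-U)\phi=2\pi i\,\bar{\mathsf n}_1\psi .\tag{3.3}$$

**Lemma 3.1.** The following hold locally uniformly on $\mathcal O$.

(a) For fixed $k$ and $X_i\in\{A,D\}$, we have $|\langle\psi,X_1(u_1)\cdots X_k(u_k)\psi\rangle|\le C\prod_i|\Lambda(u_i)|$.

(b) $\|\ell(u)\Phi_0\|\le C$.

(c) $\partial_s^2\log\Lambda(u)=O(1/L)$.

*Proof.* (a) Apply (3.1) $k$ times and then use (3.2). There are $O(L^r)$ terms in which $r$ roots have been replaced. In each, the ratios of determinants telescope to an $r\times r$ minor of the matrix with columns $M^{-1}(M_j(u_i))_j$. This minor carries a factor $L^{-r}$.

Each $\mathfrak a(u_i)$ occurs at most to the first power: when $X_i$ acts diagonally, when $u_i$ is later replaced, or in the final minor. After division by $\prod_i\Lambda(u_i)$, it therefore contributes at most $(1+|\mathfrak a(u_i)|)/|1+\mathfrak a(u_i)|\le C/|\operatorname{Im}u_i|$.

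What remains is a product of boundedly many brackets and their inverses. The denominators that can vanish have arguments $u_i-u_j$ or $u_i-\lambda_j$, possibly shifted by $\pm\eta$. Since $|[w]|\ge|\mathfrak s(\operatorname{Im}w)|$, Lemma 2.3 applies.

(b) The operator $\partial_{\xi_1}T(u)$ is a combination of the operators $\mathsf nX(u)\mathsf n$, with $\mathsf n\in\{\mathsf n_1,1-\mathsf n_1\}$ and $X\in\{A,D\}$. The coefficients are independent of $L$ and have poles only at $\pm\eta/2$. Since $\mathsf n_1\psi=D(\eta/2)\psi/\Lambda(\eta/2)$, part (a) with $k\le4$ and Lemma 2.3 give the claim.

(c) The Bethe equations give $\partial_s\lambda_j=O(L^{-1})$ and $\partial_s^2\lambda_j=O(L^{-2})$. Differentiate $\log\Lambda$ twice on $\mathcal O^+$, and use $|\mathfrak a(u)|\le C/(L\operatorname{Im}u)$. The lower half follows by conjugation. Now apply Lemma 2.3 to $L\,\partial_s^2\log\Lambda$. ∎

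**Proposition 3.2.** There is a holomorphic germ $\xi\mapsto\Phi_\xi\perp\psi$ extending $\Phi_0$ such that
$$(1-U)\Phi_\xi=\ell(\eta/2+\xi)\Phi_0+O(\xi^L),\qquad(1-U)\Phi_0=i\,\bar{\mathsf e}_1\psi .$$
Put $\Phi_\star=\phi$. Then $\langle\Phi_{\bar\alpha},\Phi_\beta\rangle$ has the same Taylor coefficients, of order less than $L/2$ in each complex index, as a function $\mathcal K(\alpha,\beta)$ that is holomorphic for $\bar\alpha,\beta\in\mathcal O^+-\eta/2$. This function satisfies
$$\mathcal K(\alpha,\beta)=\big(F_\alpha(1)F_\beta(1)+F_\alpha(N)F_\beta(N)\big)\log L+O(y^{-C}),\tag{3.4}$$
where $y$ is the distance of the complex indices from the lines $|\operatorname{Im}\xi|=\zeta/2$.

*Proof.* In Steps 1–3, $L$ is fixed and the $\xi_x$ are small, real and distinct.

*Step 1: definition of $\Phi_\xi$.* Splitting off the first site gives the composite-model formula [KBI]
$$\mathsf f(\nu,v_1)\,\Psi(\nu)=|+\rangle\otimes\Psi'(\nu)+\sum_k\mathsf g(\nu_k,v_1)\,\mathsf f(\nu_{\hat k},\nu_k)\,|-\rangle\otimes\Psi'(\nu_{\hat k}),$$
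where $\Psi'$ does not depend on $v_1$. Setting $\nu_k=v_1$ shows that $|-\rangle\otimes\Psi'(\nu_{\hat k})=\Psi(\nu^{k\to v_1})$. Hence $\partial_{\xi_1}\Psi=\mathcal R_{\xi_1}\Psi$, where, with $v=\eta/2+\xi$,
$$\mathcal R_\xi G=\sum_k\big(\partial_v\mathsf g(\nu_k,v)\,G^{k,v}-\mathsf t(\nu_k,v)\,G\big).$$
The poles at $\nu_k=v$ cancel in this expression.

Put $\mathcal R_\star=0$ and $\delta_\beta=\sum_k\dot\lambda_k^\beta\partial_{\nu_k}$. Define $\Phi_\beta$ as the component orthogonal to $\psi$ of $(\delta_\beta+\mathcal R_\beta)\Psi(\lambda)/\mathcal S(\lambda)$. Then $\Phi_{\xi_1}=\partial_{\xi_1}\psi$ modulo $\psi$. The definition is covariant under the unitaries $\check R$ that reorder the sites.

*Step 2: a symmetry.* Normalize $R(w)$ by dividing by $[w+\eta]$, and write $R_{jk}=R_{jk}(\xi_j-\xi_k)$. Then
$$T(v_1)\propto R_{1L}\cdots R_{12},\qquad T(v_2)\propto R_{12}^{-1}R_{2L}\cdots R_{23}.$$
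Let $\mathsf h=R_{12}^{-1}R'_{12}$. Differentiating the eigenvalue equations gives, modulo $\psi$,
$$\ell(v_2)\,\partial_{\xi_1}\psi=-\mathsf h\psi,\qquad\ell(v_1)\,\partial_{\xi_2}\psi=-\mathsf P(v_1)\,\mathsf h\psi .$$
The exchange relation $\psi(\xi_1,\xi_2)\propto R_{12}^{-1}P\,\psi(\xi_2,\xi_1)$ gives $\partial_{\xi_2}\psi=\Phi_{\xi_2}+\mathsf h\psi$ modulo $\psi$. Therefore
$$\ell(v_1)\Phi_{\xi_2}=\ell(v_2)\Phi_{\xi_1}=-\bar{\mathsf h}\psi .\tag{3.5}$$
By covariance, the first equality holds for every pair of sites. Letting all $\xi_x\to0$ proves the first two identities of the proposition.

*Step 3: an exact formula.* Take $\alpha\in\{\star,\xi_j\}$ and $\beta\in\{\star,\xi_i\}$ with $i\ne j$. Reorder the sites so that $j$ is first. Let $\partial_\alpha$ denote differentiation of the model at fixed $\nu$. Then
$$\langle\partial_\alpha\psi,\Psi(\nu)\rangle=Y(\nu)\mathcal S(\nu),\qquad Y=\frac{(\partial_\alpha-\mathcal R_\alpha)\mathcal S}{\mathcal S}.$$
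With $v=\eta/2+\beta$, it follows that
$$\langle\Phi_\alpha,\Phi_\beta\rangle=\delta_\beta Y(\lambda)+\sum_k\omega_k\big(Y(\lambda^{k\to v})-Y(\lambda)\big),\qquad\omega_k=\partial_v\mathsf g(\lambda_k,v)\,\frac{\mathcal S^{k,v}(\lambda)}{\mathcal S(\lambda)} .\tag{3.6}$$
The sum is absent if $\beta=\star$.

The function $\mathfrak a$ vanishes at $v$ throughout the deformation $\alpha$. It also vanishes at $v'=\eta/2+\alpha$. So the columns $M_j(v)$ and $M_j(v')$ in (3.6) are $\mathsf t(\lambda_j,v)$ and $\mathsf t(\lambda_j,v')$.

For complex indices, define $\mathcal K(\alpha,\beta)$ as the right side of (3.6) with these columns. It is regular at $v=v'$ by Step 1, and continuous in the $\xi_x$. Use half of the sites for $\alpha$ and the other half for $\beta$, take divided differences, and let $\xi_x\to0$. This proves the assertion about Taylor coefficients.

It remains to estimate $\mathcal K$ in the homogeneous model. Apart from the removable one at $v=v'$, every denominator involving $v$ or $v'$ is at least $\epsilon y$. So all constants below are polynomial in $1/y$. By the maximum principle, we may keep $v$ and $v'$ apart.

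*Step 4: the determinant.* Let $\varepsilon_k=\mathcal Z(\nu_k)-k+\frac{N+1}2$. At $\nu=\lambda$,
$$\varepsilon_k=0,\qquad\partial_\alpha\varepsilon_k=F_\alpha(k),\qquad\delta_\beta\varepsilon_k=-F_\beta(k),\qquad\delta_\beta\partial_\alpha\varepsilon_k=O(1/L).$$
We have $M_j(u)=2\pi iK(\lambda_j-u)-(1+\mathfrak a(u))\mathsf t(u,\lambda_j)$. The difference $\mathsf t(u,\mu)-\mathcal Z'(u)/(\mathcal Z(u)-\mathcal Z(\mu))$ is smooth near $[-Q,Q]^2$, uniformly in $L$. Therefore
$$M(\nu)_{jk}=2\pi i\,e^{i\pi\varepsilon_k}\mathcal Z'(\nu_k)\,(\mathsf C_{jk}+\tilde{\mathsf B}_{jk}),\qquad\mathsf C_{jk}=\frac{\sin\pi\varepsilon_k}{\pi(k-j+\varepsilon_k)} .\tag{3.7}$$
At the base point, $\mathsf C=1$ and $\tilde{\mathsf B}=\mathsf B$.

The first and mixed derivatives of $\mathsf C$ are bounded in operator norm, by Hilbert's inequality. The matrix $\tilde{\mathsf B}$ and its first and mixed derivatives have entries $L^{-1}b_k(\lambda_j)$, with $b_k$ bounded in $C^2$. Expanding $b_k$ in a Fourier series shows that their trace norms are bounded. The prefactors in (3.7) contribute $O(1)$ to the mixed derivative of the logarithm. Hence
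$$\delta_\beta\partial_\alpha\log\det M=\operatorname{tr}(\delta_\beta\partial_\alpha\mathsf C)-\operatorname{tr}(\partial_\alpha\mathsf C\,\delta_\beta\mathsf C)+O(1).$$
The two traces give
$$\frac{\pi^2}3\sum_kF_\alpha(k)F_\beta(k)-\sum_{j\ne k}\frac{F_\alpha(k)F_\beta(j)}{(j-k)^2},$$
which equals
$$\sum_kF_\alpha(k)F_\beta(k)\sum_{j\in\mathbb Z\setminus[1,N]}\frac1{(j-k)^2}+\frac12\sum_{j\ne k}\frac{(F_\alpha(j)-F_\alpha(k))(F_\beta(j)-F_\beta(k))}{(j-k)^2}.$$
Since $F_\alpha(k)$ is Lipschitz in $k/L$, this is the right side of (3.4).

*Step 5: the other terms.* By (3.7), $M^{-1}$ and its first derivatives have operator norm $O(1/L)$. Pairing them with two vectors whose entries are bounded therefore gives $O(1)$. Also $\dot\lambda_k$ and $\omega_k$ are $O(1/L)$. Up to a constant, $Y$ is the sum of three parts.

* The part $\partial_\alpha\log\det M$ contributes the term of Step 4, plus $\sum_k\partial_v\log\mathsf g(\lambda_k,v)\,\partial_\alpha\big(M^{-1}(\mathsf t(\lambda_j,v))_j\big)_k=O(1)$.
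* The numerator of Slavnov's prefactor and the $\mathsf t$-term of $\mathcal R_\alpha$ give $\sum_kb(\nu_k)$, with $b$ and $b'$ bounded. They contribute $O(1)$.
* The last part is $-\sum_l\partial_{v'}\mathsf g(\nu_l,v')\,\mathcal S^{l,v'}/\mathcal S$. By (3.2), it is a pairing of $M(\nu)^{-1}$ with two bounded vectors, so it and its $\delta_\beta$-derivative are $O(1)$. At $\lambda^{k\to v}$, its $l$-th term times $\omega_k$ is a bounded multiple of a minor, as in Lemma 3.1. This minor is $O(L^{-2})$ for $l\ne k$ and $O(L^{-1})$ for $l=k$. The double sum is $O(1)$. ∎

## 4. A single sound mode

Write $U=e^{iq}$ with $q\in(-\pi,\pi]$. Let $X_q$ be the momentum-$q$ component of a vector $X$, and let $\Pi$ be the projection onto $q\neq0$. We write $X\approx X'$ if $\|X-X'\|\le C$.

A common shift of all the $\xi_x$ does not change $\psi$, so $\Pi\Phi_0=\Phi_0$. Define $\tau=(1-U)^{-1}\Phi_0$, with $\Pi\tau=\tau$.

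**Proposition 4.1.** Fix $\theta\in(0,\zeta)$. There are numbers $Z_L\to Z$, $\rho_L\to\rho(Q)$, $\mathsf v_L\to\mathsf v$, $x_L\to\operatorname{Re}z_\theta$ and $y_L\to\operatorname{Im}z_\theta$ such that
$$\phi\approx-\frac{Z_L}{\rho_L}(1-U)\tau,\qquad H\tau\approx\mathsf v_L|q|\,\tau,\qquad(1-\mathsf P_\theta)\tau\approx(y_L|q|-ix_Lq)\,\tau,\tag{4.1}$$
$$\sum_{q\ne0}\Big(\|\phi_q\|-Z_L\sqrt{\tfrac{2\pi}{L|q|}}\Big)^2\le C.\tag{4.2}$$

*Proof.* Put $Z_L=F_\star(N)$, $\rho_L=-F_0(N)$, $F'=\partial_\xi F_\xi(N)|_{\xi=0}$ and $\mathsf v_L=-F'/\rho_L$. At $k=1$, the values of $F_\star$ and $F_0$ are the same as at $k=N$, while $\partial_\xi F_\xi|_0$ has the opposite sign. The first relation in (4.1) now follows from (3.4).

*The sum rule.* Let $\Phi'=\partial_\xi\Phi_\xi|_0$ and $\mathsf j_x=i[\mathsf e_{x-1},\mathsf e_x]$. Since $i[H,\mathsf e_1]=\mathsf j_1-\mathsf j_2$, Proposition 3.2 gives
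$$\Pi\Phi'=iUH\tau,\qquad(1-U)\Phi'=i\,\Pi\,\mathsf j_2\psi .$$
In particular $q^2\tau\approx0$ and $qH\tau\approx0$.

Let $X^\pm=\phi\pm(Z_L/F')\Phi'$. By (3.4),
$$\|X^\pm\|^2=4Z_L^2\log L+O(1).\tag{4.3}$$
By (3.3), $(1-U)X^\pm=i\Pi O_1\psi$, where $O_x=2\pi\mathsf n_x\pm(Z_L/F')\mathsf j_{x+1}$ is local and self-adjoint. Hence
$$|1-e^{iq}|^2\big(\|X^\pm_q\|^2-\|X^\pm_{-q}\|^2\big)=\frac1L\sum_xe^{-iqx}\langle\psi,[O_0,O_x]\psi\rangle .\tag{4.4}$$
The sum has boundedly many terms. The commutator $[\mathsf j_0,\mathsf j_x]$ is real and antisymmetric, so its expectation is zero. The coefficient of $q$ in the sum is therefore determined by $G=\sum_xx\langle\psi,[\mathsf n_x,\mathsf j_0]\psi\rangle$.

To compute $G$, note that $\partial_u^2\log(T/\mathsf a)$ at $\eta/2$ equals $\pm i\sum_x\mathsf j_x$. Its eigenvalue is $-2\pi i\sum_kp'(\lambda_k)$. Both statements hold with a twist, which a gauge transformation spreads evenly over the $L$ bonds. The Hellmann–Feynman formula, (2.1) and (2.2) give
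$$|G|=\Big|\partial_s\sum_kp'(\lambda_k)\Big|=\Big|\sum_k\frac{p''(\lambda_k)F_\star(k)}{\mathcal Z'(\lambda_k)}\Big|=2|F'|Z_L+O(1/L).$$
So the right side of (4.4) is $L^{-1}\big((\pm8\pi Z_L^2+O(1/L))q+O(q^3)\big)$, with opposite signs for the two vectors. Let $X$ be the vector for which the sign is positive. Then
$$\|X_q\|^2-\|X_{-q}\|^2=\frac{8\pi Z_L^2}{Lq}+O(1/L)\qquad(q>0).\tag{4.5}$$
The sum of (4.5) over $q>0$ is $4Z_L^2\log L+O(1)$, the same as (4.3). Subtracting gives $\sum_{q<0}\|X_q\|^2\le C$. In the same way, the other vector is bounded on $q>0$.

Since $X^++X^-=2\phi$, equation (4.5) and its mirror image give (4.2). They also give $\Pi\phi\approx\pm\operatorname{sgn}(q)(Z_L/F')\Pi\Phi'$, that is, $(H\pm\mathsf v_L|q|)\tau\approx0$ for one choice of sign. Since $H\ge0$, this holds with the minus sign.

*The transfer matrices.* For $u=\eta/2+\xi\in\mathcal O^+$, define $\alpha^\circ(u)$ and $\beta^\circ(u)$ by
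$$F_\xi(k)=\alpha^\circ F_0(k)+\beta^\circ\,\partial_\xi F_\xi(k)|_0,\qquad k=1,N.$$
Let $V(u)=\ell(u)\tau-\alpha^\circ\Phi_0-\beta^\circ\Pi\Phi'$. Map $\mathcal O^+$ conformally onto the unit disc, sending $\eta/2$ to $0$. This map is bi-Hölder. Let $V_k$ be the Taylor coefficients of $V$ in the new coordinate.

For $k<L/2$, Proposition 3.2 bounds $\|V_k\|^2$ by a diagonal Taylor coefficient of the corresponding combination of $\mathcal K$. In that combination the term in $\log L$ cancels. Cauchy's estimate gives $\|V_k\|\le C(1+k)^C$. For $k\ge L/2$ the same bound holds, because $\|\ell(u)\tau\|\le CL$ by Lemma 3.1(b). After shrinking $\mathcal O$, we obtain $\|V(u)\|\le C(\operatorname{Im}u)^{-C}$.

To cross the real axis, let $\gamma(u)=M^{-1}(M_j(u))_j/(1+\mathfrak a(u))$. At a zero $\lambda_k$ of the denominator, the numerator is the $k$-th basis vector. So $\gamma_1$ and $\gamma_N$ are holomorphic on $\mathcal O$, and they are $O(1/L)$ by Lemma 2.3. They satisfy $\gamma_1(-u)=-\gamma_N(u)$. On $\mathcal O^+$ they differ from $\dot\lambda_1^\xi$ and $\dot\lambda_N^\xi$ by $O(L^{-1}e^{-\epsilon L\operatorname{Im}u}/\operatorname{Im}u)$.

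Define $\alpha(u)$ and $\beta(u)$ as before, with $\gamma$ in place of $\dot\lambda^\xi$. They are bounded and holomorphic on $\mathcal O$, with $\alpha$ odd and $\beta$ even. The vector
$$\tilde V(u)=\big(\ell(u)+i\alpha(u)\sin q-i\beta(u)H\big)\tau$$
is $O((\operatorname{Im}u)^{-C})$ on $\mathcal O^+$. The reflection $x\mapsto1-x$ fixes $\tau$, because $(U+U^{-1}-2)\tau=i\bar{\mathsf e}_0\psi$. Hence $\|\tilde V(-u)\|=\|\tilde V(u)\|$, and Lemma 2.3 gives $\tilde V(u_\theta)\approx0$.

This is the last relation in (4.1), with $x_L=\alpha(u_\theta)$ and $y_L=i\beta(u_\theta)\mathsf v_L$. Their limits follow from (2.1) when $\theta\ne\zeta/2$. Vitali's theorem gives convergence at $\zeta/2$, and continuity of $z_\theta$ there. ∎

## 5. The covariance

From now on, limits in $L$ are taken along a fixed ultrafilter. Every local limit point arises in this way.

We allow each row of squares its own parameter, chosen from a fixed finite subset of $(0,\zeta)$. We call the resulting measure *layered*. Identify a function $F$ of a row with the vector $F\psi$. The rows then form a Markov chain with kernels $\mathsf P_\theta$ and invariant law $\psi^2$.

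The mean vertical increment across a row with parameter $\theta$ is $1-(\pi i)^{-1}\partial_s\log\Lambda(u_\theta)$. By (2.1), it tends to $m_\theta$ when $\theta\ne\zeta/2$. By Lemma 3.1(a) and Vitali's theorem, this also holds at $\zeta/2$, and $m_\theta$ is continuous there. Lemma 2.1 gives $|m_\theta|\le m$.

For scaling limits, let row $t$ have parameter $\Theta(t/n)$, where $\Theta$ is a step function with finitely many steps. Put $\mathbf z(x,t)=x+\int_0^tz_{\Theta}$. Call $\varphi$ a *test measure* if it is a finite sum of mean-zero pieces of the following kinds:

* a smooth compactly supported density inside one layer;
* a smooth density on a horizontal segment, or on a vertical segment within one layer;
* a Schwartz density on a horizontal line.

**Proposition 5.1.** Formula (1.2) holds in every layered limit measure. For every test measure, $\operatorname{Var}h_n(\varphi)$ tends to (1.1). This is unchanged if the pieces and layer boundaries are moved by $O(1/n)$.

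*Proof.* Consider a path of $r$ steps going up, right or left. Treat the last two kinds as rows with $\theta=0$ and $\theta=\zeta$. The characteristic function of the number of descents along the path, evaluated at $2\pi s$, is $\langle\psi,\prod_iT_s(u_{\theta_i})\psi\rangle/\prod_i\Lambda(u_{\theta_i})$. Expand $\psi$ about the twisted eigenvector, to second order in $s$. By Lemma 3.1(c),
$$\operatorname{Var}\big(h(y)-h(x)\big)=\frac2{\pi^2}\Big\langle\phi,\Big(1-\prod_i\mathsf P_{\theta_i}\Big)\phi\Big\rangle+O(r/L).\tag{5.1}$$

Let $\varpi_L$ be the joint spectral measure of $\phi$ for $q$ and the finitely many operators $\mathsf P_\theta$. Denote their eigenvalues by $\Lambda_\theta$. Put
$$\chi=\min\Big(1,\ \max_\theta|1-\Lambda_\theta-y_L|q|+ix_Lq|\,/\,|q|\Big),$$
with $\chi=1$ at $q=0$. By (4.1), $\int\chi^2d\varpi_L\le C$. By (4.2), each dyadic shell in $|q|$ has bounded mass.

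Call a spectral point *good* if $|q|$ and $\chi$ are at most a small fixed $\epsilon$. The other points have bounded total mass. At a good point, $|1-\Lambda_\theta|\asymp1-|\Lambda_\theta|\asymp|q|$.

Let $o$ be the point $q=0$, $\Lambda_\theta=1$. These bounds show that the $\delta$-neighbourhood of $o$ contributes $O(r\delta)$ to (5.1), uniformly in $L$. So (5.1) passes to the limit, with the vague limit $\varpi$ of $\varpi_L$ away from $o$, and $\int\chi^2d\varpi<\infty$.

Let $w$ be the embedded displacement of the path, and $t$ the number of rows it crosses. At good points,
$$\prod_i\Lambda_{\theta_i}=e^{iq\operatorname{Re}w-|q|\operatorname{Im}w}+O\big((\chi+|q|)\,|q|t\,e^{-\epsilon|q|t}\big).\tag{5.2}$$
The error term has bounded integral. Thus the variance is
$$\frac2{\pi^2}\int\big(1-e^{-|q|\operatorname{Im}w}\cos(q\operatorname{Re}w)\big)\,d\varpi+O(1).$$
By (4.2) and the triangle inequality in $L^2$, the square root of this integral is $Z\sqrt{2\log|w|}+O(1)$. This proves (1.2).

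Next, $\operatorname{Var}h_n(\varphi)=\pi^{-2}\int\Xi_n\,d\varpi$, where $\Xi_n=\iint\operatorname{Re}\prod_i\Lambda_{\theta_i}\,\varphi(dx)\varphi(dy)$ and the product runs along a path between $\lfloor nx\rfloor$ and $\lfloor ny\rfloor$. This is a bounded, non-negative quadratic form in $\varphi$.

Suppose a piece is smooth in a direction whose eigenvalue is $\Lambda$. Summation by parts gives $\Xi_n\le C/(n|1-\Lambda|)$. If all such eigenvalues equal $1$, then $\Xi_n=0$ because the piece has mean zero. So $\Xi_n\to0$ pointwise, and the points that are not good contribute $o(1)$.

At good points, $\Xi_n\le C\min(n|q|,1/(n|q|))$, so only $|q|\asymp1/n$ matters. In that range $\chi\to0$ in measure. By (4.2), the image of $\varpi$ under $k=nq$ tends to $Z^2dk/|k|$. By (5.2), the limit of the variance is
$$\frac{Z^2}{\pi^2}\int\frac{dk}{|k|}\iint e^{ik\operatorname{Re}w-|k||\operatorname{Im}w|}\varphi(dx)\varphi(dy),\qquad w=\mathbf z(y)-\mathbf z(x),$$
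which equals (1.1). ∎

## 6. Gaussianity

Until §6.4, all rows have the same parameter $\theta$. Put $y=\operatorname{Im}z_\theta$. The symbol $o(1)$ refers to $L\to\infty$ followed by $n\to\infty$, and $F\simeq G$ means $\|F-G\|_2=o(1)$.

Let $\mathscr S_0$ be the space of real functions $f$ with $\hat f\in C_c^\infty(\mathbb R\setminus\{0\})$. For a field $O_x$, write $O(f)=\sum_{x\in\mathbb Z}f(x/n)\bar O_x$. Set
$$\mu=\frac{\pi\rho(Q)}Z,\qquad\kappa=\frac{2Z^2}\pi,\qquad\mathcal D=-\operatorname{Re}z_\theta\,\partial-y|\partial|,\qquad\mathcal V(f)=\kappa\langle f,|\partial|f\rangle .$$
A vector of bounded norm has mass $o(1)$ on $|q|\asymp1/n$. Since $\bar\sigma(1)\psi=\frac i\pi(1-U)\phi$ and $\bar{\mathsf e}_1\psi=-i(1-U)^2\tau$, Proposition 4.1 gives $\|\sigma(f)\|_2^2\to\mathcal V(f)$ and
$$\mathsf e(f)1\simeq\mu\sigma(f),\qquad n(\mathsf P-1)\mathsf e(f)1\simeq\mu\sigma(\mathcal Df),\qquad n(\mathsf P^*-1)\mathsf e(f)1\simeq\mu\sigma(\mathcal D^*f).\tag{6.1}$$
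All statements in this section are uniform over bounded families in $\mathscr S_0$ with Fourier support in a fixed compact subset of $\mathbb R\setminus\{0\}$.

Let $S^t_x$ be the $\theta$-derivative of the log-weight of the square with upper right corner $(x,t+1)$. Put
$$S^t[f]=n\sum_x\big(f(\tfrac xn)-f(\tfrac{x-1}n)\big)S_x^t .$$
Differentiating the exchange relation gives Sutherland's equation $[T,\mathsf e_x]=i(\partial_{\xi_x}-\partial_{\xi_{x+1}})T$. In probabilistic terms,
$$n[\mathsf P,\mathsf e(f)]F=\mathbb E\big[S^0[f]\,F(\sigma_1)\,\big|\,\sigma_0\big].\tag{6.2}$$
With (6.1), this yields
$$\mathbb E\big[S^t[f]\,\big|\,\sigma_t\big]\simeq\mu\sigma_t(\mathcal Df),\qquad\mathbb E\big[S^t[f]\,\big|\,\sigma_{t+1}\big]\simeq-\mu\sigma_{t+1}(\mathcal D^*f).\tag{6.3}$$

### 6.1 One row between two others

**Lemma 6.1.** The probability $P_r$ that $r$ given consecutive spins of a row are equal is at most $C^r/r!^2$.

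*Proof.* Let $E(L,N)$ be the lowest eigenvalue of $\sum_x\mathsf e_x$. Cutting or gluing a bond changes it by $O(1)$. So $E(L,N)/L$ tends to a convex function $\mathcal E(d)$ of the density $d$, and $E(L,N)\ge L\mathcal E(N/L)-C$ for all $L$ and $N$.

For our sequence, (2.1) gives $E(L,N)=-2\pi\sum_jp(\lambda_j)=L\mathcal E(N/L)+O(1)$, where $\mathcal E=-2\pi\int_{-Q}^Q p\rho$. We have $\mathcal E(0)=\mathcal E(1)=0$, $\mathcal E(d)=\mathcal E(1-d)<0$, and $\mathcal E(d)/d>-2\pi p(0)=\mathcal E'(0)$. So every supporting line of $\mathcal E$ at $N/L$ is at most $-\epsilon$ at both $0$ and $1$.

It follows that $H\ge\epsilon r-C$ on vectors supported on our event $A_r$. On the other hand, only swaps at the two ends contribute to $\langle1_{A_r}\psi,H1_{A_r}\psi\rangle$, which is therefore at most $C\sqrt{P_rP_{r-1}}$. Hence $P_r\le Cr^{-2}P_{r-1}$. ∎

Let $\mathcal F$ be generated by the height differences between vertices not in row $1$. Put
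$$J_x=h(x,1)-h(x,0),\qquad\Sigma_x=S^0_x-S^1_x,\qquad\Sigma[g]=S^0[g]-S^1[g],$$
$$\mathfrak A_x=\sum_{x'}\operatorname{Cov}(J_x,\Sigma_{x'}\,|\,\mathcal F),\qquad\mathfrak A\{w\}=\frac1n\sum_xw(x/n)\,\mathfrak A_x .$$

**Lemma 6.2.** Let $f,g\in\mathscr S_0$. The following hold on the cylinder and in the limit measure.

(a) $\mathbb E[\Sigma[g]\,|\,\mathcal F]\simeq0$ and $\sigma_1(f)\simeq\sigma_0(f)$.

(b) $\operatorname{Var}(\Sigma[g]\,|\,\mathcal F)\le nW$ for a variable $W$ with $\mathbb Ee^{\epsilon W}\le C$.

(c) Up to errors $o(1)$ in $L^1$,
$$\mathbb E\big[\Sigma[g]\,\sigma_1(f)\,\big|\,\mathcal F\big]=-\mathfrak A\{g'f'\},\qquad\mathbb E\big[\Sigma[g]\,e^{i\sigma_1(f)}\,\big|\,\mathcal F\big]=-i\,\mathfrak A\{g'f'\}\,e^{i\sigma_0(f)} .$$

*Proof.* Given $\mathcal F$, the sequence $(J_x)$ is a nearest-neighbour Markov field. The value $J_x$ is forced unless $h(x,0)=h(x,2)$. Suppose $x$ is a local extremum of $h(\cdot,0)$. Either one of $J_{x-1},J_x,J_{x+1}$ is forced, or all four values of $(J_{x-1},J_{x+1})$ are allowed, with comparable local weights. So two copies can be coupled with uniformly positive probability at each such extremum.

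Let $d(x,x')$ be the least number of extrema on an arc from $x$ to $x'$. The coupling gives, for some $\varrho<1$ and every function $F$ of $J$,
$$|\operatorname{Cov}(\Sigma_x,F\,|\,\mathcal F)|\le C\sum_{x'}\varrho^{d(x,x')}\operatorname{osc}_{x'}F,\tag{6.4}$$
where $\operatorname{osc}_{x'}$ is the oscillation in the variable $J_{x'}$.

If the run of equal spins containing $x'$ has length at most $t+|x'-x|^{1/2}$ for every $x'$, then $\sum_{x'}\varrho^{d(x,x')}\le Ct$. By Lemma 6.1, this sum therefore has an exponential tail. Jensen's inequality gives (b). The same bounds show that $\mathfrak A_x$ is approximable by local functions in every $L^p$, uniformly in $L$. In the limit measure, they show that $J$ has trivial tail given $\mathcal F$.

Sutherland's equation, applied to the two rows of squares, gives $\mathbb E[\Sigma_x|\mathcal F]=\mathsf e'_x-\mathsf e'_{x-1}$. Here $\pm\mathsf e'_x$ is the normalized conditional partition function with $\mathsf e$ inserted on the two vertical increments at $x$.

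An off-diagonal insertion assigns different values of $h(x,1)$ to the left and right sides. We can repair this by raising the lower side, which changes heights only along a monotone run of $h(\cdot,0)$ next to $x$. Thus $|\mathsf e'_x|\le C^r$, where $r$ is the total length of the runs next to $x$. So $\mathsf e'_x$ has the same approximation property as $\mathfrak A_x$.

After summation by parts, $\mathbb E[\Sigma[g]|\mathcal F]$ is an average of the stationary sequence $\mathsf e'_x$ with smooth weights of total mass zero. The same is true, for the sequence $J_x$, of
$$X:=\sigma_1(f)-\sigma_0(f)=-\sum_x\big(f(\tfrac{x+1}n)-f(\tfrac xn)\big)J_x .$$
The mean ergodic theorem gives (a).

The first formula in (c) follows from (a) and (6.4). For the second, fix $x$ and $k$, and write $X=X'+X''$, where $X'$ contains the terms within distance $k$ of $x$. Then
$$e^{iX}=e^{iX''}+iX'+O(k^2/n^2+k|X|/n).$$
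By (6.4), $|\operatorname{Cov}(\Sigma_x,e^{iX''}|\mathcal F)|\le\frac Cn\sum_{|x'-x|>k}\varrho^{d(x,x')}$. Sum over $x$ with the weights of $\Sigma[g]$, use (a), and let $n\to\infty$ and then $k\to\infty$. ∎

### 6.2 The noise strength is deterministic

We do not assume that the limit measure is ergodic. The next lemma replaces ergodicity. Let $\mathcal I$ be the $\sigma$-field of $\mathbb Z^2$-invariant events.

**Lemma 6.3.** In the limit measure, $\mathbb E[\mathfrak A_0\,|\,\mathcal I]=-2\mu\kappa y$ almost surely.

*Proof.* Let $\chi$ be bounded and horizontally invariant. Suppose it is almost surely equal both to a function of the half-plane $t\le1$ and to a function of the half-plane $t\ge1$. By conditional tail triviality, $\chi$ is $\mathcal F$-measurable.

Let $G$ be $\sigma_1(f)$ or $e^{i\sigma_1(f)}$. Apply (6.3) and the Markov property on the cylinder, first with local functions of the appropriate half-plane in place of $\chi$. Since $-\mathcal D-\mathcal D^*=2y|\partial|$, we get
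$$\mathbb E\big[\chi\,\Sigma[g]\,G\big]=2\mu y\,\mathbb E\big[\chi\,\sigma_1(|\partial|g)\,G\big]+o(1)\|\chi\|_\infty.\tag{6.5}$$
Fix $f$ with $\langle f,|\partial|f\rangle=1$, and take $g=|\partial|^{-1}f$. Lemma 6.2(c) gives
$$2\mu y\,\mathbb E[\chi\,\sigma_1(f)^2]=-\mathbb E[\chi\,\mathfrak A_0]+o(1)\|\chi\|_\infty .\tag{6.6}$$

Let $\chi$ range over invariant functions of $\sigma_1$. Then (6.6) shows that the horizontal ergodic average of $\sigma_1(f)^2$ converges in $L^1$, as $n\to\infty$, to a function $\hat\kappa(\sigma_1)$. This function has mean $\kappa$, and its definition does not involve $\theta$. By Lemma 6.2(a), $\hat\kappa(\sigma_0)=\hat\kappa(\sigma_1)$, so $\hat\kappa$ is $\mathcal I$-measurable. Every bounded $\mathcal I$-measurable $\chi$ is also allowed in (6.6). Hence
$$\mathbb E[\mathfrak A_0\,|\,\mathcal I]=-2\mu y\,\hat\kappa .$$

On the cylinder, $\sum_xS^0_x$ is, up to a constant, the $\theta$-derivative of the log-probability of one step. Moreover $\mathbb E[\sum_xS^1_x|\sigma_1]$ equals that constant, and $\mathbb E[\sum_x\Sigma_x|\mathcal F]=0$. So for every function $\chi$ of $\sigma_0$,
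$$\partial_\theta\mathbb E[\chi J_0]=\mathbb E[\chi\,\mathfrak A_0].$$
By Lemma 3.1(a), $\mathbb E[\chi J_0]$ is holomorphic in $\theta$ near $[0,\zeta]$ and bounded by $C\|\chi\|_2$. The identity therefore passes to the limit, first for local $\chi$ and then for all bounded $\chi$.

Take $\chi$ to be a bounded function of $\hat\kappa$, and integrate over $\theta\in[0,\zeta]$. At the endpoints, $J_0$ equals $\sigma_0(1)$ and $-\sigma_0(0)$. The ergodic average of $\sigma_0$ is $m$, by Proposition 5.1. Therefore
$$m\,\mathbb E[\chi]=\mu\,\mathbb E[\chi\hat\kappa]\int_0^\zeta\operatorname{Im}z_\theta\,d\theta .$$
So $\hat\kappa$ is constant, and equal to $\kappa$. ∎

We use this through the following **averaging rule**. By the ergodic theorem, the average of $\mathfrak A\{w\}$ over $k$ consecutive rows tends in $L^1$ to $-2\mu\kappa y\int w$, as $n\to\infty$ and then $k\to\infty$. So in an average over rows, we may replace $\mathfrak A\{w\}$ by this constant whenever it multiplies a bounded factor that changes by $o(1)$ in $L^2$ from one row to the next.

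Apply (6.5) with $\chi=1$ and $G=e^{is\sigma_1(f)}$, together with Lemma 6.2, stationarity and this rule. We obtain Stein's identity
$$\mathbb E\big[\sigma(f)e^{is\sigma(f)}\big]=is\,\mathcal V(f)\,\mathbb E\big[e^{is\sigma(f)}\big]+o(1).$$
Integrating in $s$ gives
$$\sigma(f)\Longrightarrow\mathcal N(0,\mathcal V(f)).\tag{6.7}$$

### 6.3 The transition kernel

**Proposition 6.4.** Let $f\in\mathscr S_0$, $f_t=e^{(t/n)\mathcal D}f$ and $w_t=\mathcal V(f)-\mathcal V(f_t)$. For fixed $T$, uniformly in $0\le t\le Tn$,
$$\mathsf P^te^{i\sigma(f)}\simeq e^{i\sigma(f_t)-w_t/2}.$$

*Proof.* For $s\in[0,1]$, put
$$Y_t=\mathsf P^te^{is\sigma(f)},\qquad\Gamma_t=e^{is\sigma(f_t)-s^2w_t/2},\qquad\delta_t=Y_t-\Gamma_t,\qquad d(s)=\max_{t\le Tn}\|\delta_t\|_2^2 .$$
Let $\omega(d)=d\log(12/d)$. We shall show that $\partial_s\|\delta_t\|_2^2\le C\omega(d)+o(1)$.

Call $F$ *slow* if $|F|\le2$ and $\langle F,HF\rangle\le C/n$. In the space $L^2(\psi^2)$,
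$$\langle F,\bar{\mathsf e}_xG\rangle=\langle F,(\bar{\mathsf e}_x1)G\rangle+\frac1{2\mathfrak s(\zeta)}\sum_\sigma\psi(\sigma)\psi(\sigma^x)\,\overline{\nabla_xF}\,\nabla_xG,$$
where $\sigma^x$ is $\sigma$ with sites $x,x+1$ swapped and $\nabla_xF=F(\sigma^x)-F(\sigma)$. So $e^{is\sigma(f)}$ is slow. The operators $\mathsf P$ and $\mathsf P^*$ preserve slowness, because they are Markov and commute with $H$. By (6.1) and the Cauchy–Schwarz inequality,
$$\langle F,\mathsf e(g)G\rangle=\mu\langle F,\sigma(g)G\rangle+o(1)\qquad\text{for slow }F,G.\tag{6.8}$$

Fix $t$. For $0\le r\le t$, let $k_r=(\mathsf P^*)^{t-r}\delta_t$ and $I_r=\langle k_r,\mathsf e(f_r)Y_r\rangle$. By (6.8),
$$I_0=-i\mu\langle\delta_t,\partial_sY_t\rangle+o(1),\qquad I_t=\mu\langle\delta_t,\sigma(f_t)Y_t\rangle+o(1).$$
By (6.2) and (6.8), $n(I_r-I_{r+1})=\mathcal B_r(Y_r)+o(1)$, where
$$\mathcal B_r(G)=\mathbb E\Big[\overline{k_{r+1}(\sigma_0)}\,\big(S^0[f_{r+1}]-\mu\sigma_1(\mathcal Df_{r+1})\big)\,G(\sigma_1)\Big].$$
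We treat the two parts of $Y_r=\Gamma_r+\delta_r$ separately.

*The main term.* By (6.3), we may replace the bracket in $\mathcal B_r(\Gamma_r)$ by $\Sigma[f_{r+1}]$, and then apply Lemma 6.2(c). The Markov property puts all values of $r$ on one probability space:
$$\frac1n\sum_{r<t}\mathcal B_r(\Gamma_r)=-\frac{is}n\sum_{r<t}\mathbb E\Big[\overline{\delta_t(\sigma_0)}\;\mathfrak A^{(t-r-1)}\{(f_r')^2\}\;\Gamma_r(\sigma_{t-r-1})\Big]+o(1),$$
where the superscript denotes a vertical shift. The averaging rule applies, by Lemma 6.2(a). We also have
$$\frac{2\kappa y}n\sum_{r<t}\|f_r'\|_2^2=w_t+o(1),\qquad\langle k_r,\Gamma_r\rangle=\langle\delta_t,Y_t\rangle-\langle k_r,\delta_r\rangle .$$
So the main term equals $is\mu w_t\langle\delta_t,Y_t\rangle+O(d)+o(1)$.

*The error term.* Write $k_{r+1}(\sigma_0)=k_r(\sigma_1)+\varepsilon_r$. Then $\mathbb E[\varepsilon_r|\sigma_1]=0$, and
$$\sum_r\|\varepsilon_r\|_2^2=\sum_r\big(\|k_{r+1}\|_2^2-\|k_r\|_2^2\big)\le d.$$
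By (6.3),
$$\mathcal B_r(\delta_r)=2\mu y\,\big\langle k_r,\sigma(|\partial|f_{r+1})\delta_r\big\rangle+\mathbb E\big[\bar\varepsilon_r\,S^0[f_{r+1}]\,\delta_r(\sigma_1)\big]+o(1).$$
In the first term, truncate $\sigma(|\partial|f_{r+1})$ at the level $C\log(12/d)$ and use (6.7). This bounds it by $C\omega(d)+o(1)$.

For the second term, note that $S^0[g]$ is the conditional expectation of $S^0[g]-S^{-1}[g]$ given the half-plane $t\ge0$, up to a term bounded in $L^2$. Apply Lemma 6.2(a),(b) to rows $-1,0,1$. This gives
$$\|S^0[f_{r+1}]\,\delta_r(\sigma_1)\|_2^2\le2n\,\mathbb E[W|\delta_r|^2]+C\le Cn\,\omega(d)+C .$$
By the Cauchy–Schwarz inequality in $r$, we get $n^{-1}\sum_r|\mathcal B_r(\delta_r)|\le C\omega(d)+o(1)$.

*Conclusion.* Summing the differences $I_r-I_{r+1}$ gives
$$\langle\delta_t,\partial_sY_t\rangle=\big\langle\delta_t,(i\sigma(f_t)-sw_t)Y_t\big\rangle+O(\omega(d))+o(1).$$
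Also $\partial_s\Gamma_t=(i\sigma(f_t)-sw_t)\Gamma_t$ exactly. Subtract and take real parts. The term containing $i\sigma(f_t)$ drops out, and we obtain
$$d(s)\le C\int_0^s\omega(d(s'))\,ds'+o(1).$$
Since $\int_0^1dx/\omega(x)=\infty$, Osgood's lemma gives $d(1)=o(1)$. ∎

### 6.4 Proofs of Theorem 1 and Corollary 3

**Proposition 6.5.** In a layered limit measure, $h_n(\varphi)$ has a GFF limit with embedding $\mathbf z$ for every test measure $\varphi$.

*Proof.* The variable $\sigma_{\lfloor nt\rfloor}(f)$ equals $h_n(\varphi)$, where $\varphi$ has density $-f'$ on the line at height $t$. Iterating Proposition 6.4 shows that any finite sum of such variables, with $f\in\mathscr S_0$, is asymptotically Gaussian with variance (1.1).

After pushing forward by $\mathbf z$, the form (1.1) is a multiple of $\int|\hat\varphi(k)|^2|k|^{-2}dk$. The line measures above have Fourier transforms $\hat g(k_1)e^{ik_2t}$ with $g\in\mathscr S_0$ and $t\in\mathbb R$, so they span a dense subspace. Approximate $\varphi$ by a finite sum of them, and apply Proposition 5.1 to the difference. ∎

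Theorem 1 is the case of constant $\Theta$ in Propositions 5.1 and 6.5.

For Corollary 3, the law $\psi^2$ of a row is the law of the $\sigma^3$ spins in the XXZ ground state, which gives Gaussianity. For $f,g\in\mathscr S_0$, the time-dependent formula follows from (3.3), (4.2) and the first two relations in (4.1). Proposition 5.1 extends it to $C_c^\infty$ by density. ∎

## 7. All slopes: proof of Theorem 2

**Lemma 7.1.** Let $0<\theta'<\theta''<\zeta$ and $0<m<1$. The model with parameter $\theta''-\theta'$ has a translation-invariant Gibbs measure with the following property. The increments along any finite up-right path have the law of the vertical increments along a column of a layered limit measure. That layered measure has one row $\theta'$ for each right step and one row $\theta''$ for each up step, in the same order.

*Proof.* Fix $k$. Up-right paths across $[0,k]^2$ correspond to words $w$ with $k$ letters $\theta'$ and $k$ letters $\theta''$.

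Consider the layered measure with rows given by $w$, and with all other rows equal to $\theta'$. Call a column *full* if its $2k$ increments across the rows of $w$ are all $+1$. We first show that on the cylinder a full column exists with probability tending to one.

Work in the limit measure. By Proposition 5.1 and the Lipschitz property, the boundary heights of a box of size $R$ lie within $\epsilon R$ of a plane of slope $(m,m_{\theta'})$, with probability tending to one as $R\to\infty$. This slope lies in the open square. So such boundary heights extend to a height function with a full central column. By recurrence, if the central box has such a boundary, then so do infinitely many disjoint horizontal translates of it. By the Gibbs property, one of these almost surely contains a full column. This proves the claim.

Let $G$ be the matrix on two consecutive increments that encodes one unit square with parameter $\theta''-\theta'$. It acts by $a$ on equal increments. On unequal increments, it has diagonal entries $c$ and off-diagonal entries $b$. The Yang–Baxter equation says that $G$ can be moved past a column of two squares with parameters $\theta',\theta''$, exchanging their order. Moreover, $G$ commutes with the projection onto a full column, and acts on a full column by the scalar $a$.

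Cut the $2k$ rows of the cylinder along the column $x=0$, and insert the $k\times k$ array of matrices $G$. The rows enter this patch in one sorted order and leave it in the opposite order. Continue them to the right until the first full column, and restore the original order there. Discard configurations with no full column. All weights are non-negative, so this defines a probability measure, and it is Gibbs inside the patch.

Now fix a path $w$ across the patch. Move the matrices $G$ on its right to the right, and those on its left around the cylinder to the left, until they reach the chosen full column. There they give the constant $a^{k^2}$. What remains is the layered measure with word $w$, conditioned on having a full column, and the path has become the column $x=0$.

Let $L\to\infty$, so that the conditioning disappears. The law of the increments across consecutive rows does not depend on the other rows. So the stated property holds for every up-right path in the patch. Average over translations and take a limit point as $k\to\infty$. ∎

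By Propositions 5.1 and 6.5, this measure has slope $(m_{\theta'},m_{\theta''})$. It satisfies the conclusions of Theorem 2, with $\mathcal C=\{x_1x_2\ge0\}$ and $\mathbf z(x)=x_1z_{\theta'}+x_2z_{\theta''}$. For $\theta'=0$, the measure of Theorem 1 has the same properties.

Now fix the parameter $\theta$ of the model, and extend $m_\vartheta$ continuously by $m_{\vartheta+\zeta}=-m_\vartheta$. Then Theorem 2 holds at every slope of the form
$$\mathbf s(m,\vartheta)=(m_\vartheta,m_{\vartheta+\theta}),\qquad0<m<1,\quad\vartheta\in\mathbb R/2\zeta\mathbb Z .$$
Indeed, by the symmetry $h\mapsto-h$ we may assume $0\le\vartheta<\zeta$. If $\vartheta+\theta<\zeta$, take $(\theta',\theta'')=(\vartheta,\vartheta+\theta)$. Otherwise take $(\theta',\theta'')=(\vartheta+\theta-\zeta,\vartheta)$ and rotate the lattice by a right angle, which exchanges $a$ and $b$.

It remains to show that these slopes cover $(-1,1)^2\setminus\{0\}$. The function $m_\vartheta$ is separately continuous in $m$ and $\vartheta$, and monotone in $\vartheta\in[0,\zeta]$. So $\mathbf s$ is continuous.

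As $m\to0$, the loop $\mathbf s(m,\cdot)$ shrinks to the origin, because $|m_\vartheta|\le m$. As $m\to1$ we have $Q\to0$, so $|m_\vartheta|\to1$ locally uniformly away from $\zeta/2+\zeta\mathbb Z$. The numbers $\vartheta$ and $\vartheta+\theta$ cannot both be near this set, so the loop approaches the boundary of the square uniformly. It satisfies $\mathbf s(m,\vartheta+\zeta)=-\mathbf s(m,\vartheta)$, so its winding number about the origin is odd.

Thus the winding number of the loop about a given point $\mathbf s\ne0$ of the open square is zero for small $m$ and odd for $m$ near $1$. The loop must pass through $\mathbf s$ for some $m$. ∎

## References

[ADHLM] E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu, *Conformal invariance of the six-vertex model's height function*, arXiv:2610.07454.

[B] R. J. Baxter, *Solvable eight-vertex model on an arbitrary planar lattice*, Phil. Trans. R. Soc. A 289 (1978).

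[BB] A. Borodin, A. Bufetov, *An irreversible local Markov chain that preserves the six vertex model on a torus*, Ann. Inst. H. Poincaré Probab. Stat. 53 (2017).

[BM] G. Benfatto, V. Mastropietro, *Renormalization group, hidden symmetries and approximate Ward identities in the XYZ model*, Rev. Math. Phys. 13 (2001).

[BO] A. Bufetov, E. Obukhov, *The limit shape of uniform alternating sign matrices*, arXiv:2612.02173.

[DKKMT] H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, *On the six-vertex model's free energy*, Comm. Math. Phys. 395 (2022).

[DKLM] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.

[DKMO] H. Duminil-Copin, A. Karrila, I. Manolescu, M. Oulamara, *Delocalization of the height function of the six-vertex model*, J. Eur. Math. Soc. 26 (2024).

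[GMT] A. Giuliani, V. Mastropietro, F. L. Toninelli, *Height fluctuations in interacting dimers*, Ann. Inst. H. Poincaré Probab. Stat. 53 (2017); *Non-integrable dimers: universal fluctuations of tilted height profiles*, Comm. Math. Phys. 377 (2020).

[H] F. D. M. Haldane, *General relation of correlation exponents and spectral properties of one-dimensional Fermi systems: application to the anisotropic $S=\frac12$ Heisenberg chain*, Phys. Rev. Lett. 45 (1980).

[K] K. K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, Comm. Math. Phys. 357 (2018); arXiv:1508.05741.

[KBI] V. E. Korepin, N. M. Bogoliubov, A. G. Izergin, *Quantum Inverse Scattering Method and Correlation Functions*, Cambridge University Press, 1993.

[KKMST] N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov, V. Terras, *Algebraic Bethe ansatz approach to the asymptotic behavior of correlation functions*, J. Stat. Mech. (2009); arXiv:0808.0227.

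[KMST] N. Kitanine, J. M. Maillet, N. A. Slavnov, V. Terras, *Master equation for spin–spin correlation functions of the XXZ chain*, Nucl. Phys. B 712 (2005).

[KMT] N. Kitanine, J. M. Maillet, V. Terras, *Correlation functions of the XXZ Heisenberg spin-1/2 chain in a magnetic field*, Nucl. Phys. B 567 (2000).

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, *Dimers and amoebae*, Ann. of Math. 163 (2006).

[NK] J. D. Noh, D. Kim, *Finite-size scaling and the toroidal partition function of the critical asymmetric six-vertex model*, Phys. Rev. E 53 (1996).

[OAI] OpenAI, *The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$*, preprint, September 2026, github.com/openai/math.

[P] B. Pozsgay, *Algebraic construction of current operators in integrable spin chains*, Phys. Rev. Lett. 125 (2020).

[Sl] N. A. Slavnov, *Calculation of scalar products of wave functions and form factors in the framework of the algebraic Bethe ansatz*, Theor. Math. Phys. 79 (1989).

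[Su] B. Sutherland, *Two-dimensional hydrogen bonded crystals without the ice rule*, J. Math. Phys. 11 (1970).

[YY] C. N. Yang, C. P. Yang, *One-dimensional chain of anisotropic spin-spin interactions I, II*, Phys. Rev. 150 (1966).
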